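# The sharp Buser inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Buser's inequality bounds the spectral gap $\lambda_1$ from above in terms of the Cheeger constant $h$ and a lower Ricci curvature bound. We find its optimal form. In nonnegative curvature it is $\lambda_1\le \frac{\pi^2}{4}h^2$, and more generally $\lambda_k\le\frac{\pi^2}{4}k^2h^2$. For every $K\in\mathbb R$ and $1<p<\infty$ we find the optimal bound for the spectral gap of the $p$-Laplacian, both on $\mathrm{RCD}(K,\infty)$ probability spaces and on closed manifolds of a given dimension. We also prove that the isoperimetric profile of every $\mathrm{RCD}(0,\infty)$ probability space is concave.

## 1. Introduction

Throughout, $(X,d)$ is a complete separable metric space with more than one point, and $m$ is a Borel probability measure of full support. The class $\mathrm{RCD}(K,\infty)$ of [AGS] contains all closed connected Riemannian manifolds with $\mathrm{Ric}\ge K$, with normalized volume. For $K=0$ it also contains convex bodies and log-concave probability measures on $\mathbb R^n$.

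Write $\operatorname{lip}f$ for the slope of $f$ and $|Df|\le \operatorname{lip} f$ for its minimal weak gradient. The perimeter $\operatorname{Per}(A)$ is the infimum of $\liminf\int\operatorname{lip}f_i\,dm$ over bounded Lipschitz $f_i\to1_A$ in $L^1$. Set
$$I(v)=\inf\{\operatorname{Per}(A):m(A)=v\},\qquad h=\inf_{0<v\le1/2}\frac{I(v)}v,$$
$$\lambda_k=\inf_{\substack{V\subset W^{1,2}\\ \dim V=k+1}}\ \sup_{f\in V\setminus\{0\}}\frac{\int|Df|^2dm}{\int f^2dm},\qquad \lambda_{1,p}=\inf_f\frac{\int(\operatorname{lip}f)^p\,dm}{\min_{c\in\mathbb R}\int|f-c|^p\,dm}.$$
The last infimum is over nonconstant bounded Lipschitz functions, and $\lambda_{1,2}=\lambda_1$. On a convex body the $\lambda_k$ are the Neumann eigenvalues.

### Previous results

Cheeger's inequality is $\lambda_1\ge h^2/4$, and its constant is optimal. For closed $n$-manifolds with $\mathrm{Ric}\ge K$, $K\le0$, Buser [Bu] proved the reverse inequality
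$$\lambda_1\le2\sqrt{(n-1)|K|}\,h+10h^2.$$
Ledoux [Le] proved the dimension-free bound $\lambda_1\le\max\{6\sqrt{|K|}h,36h^2\}$. Agol and Benson [Be] improved Buser's bound to an implicit, dimension-dependent one. Upper bounds for $\lambda_k$ of order $k^2$, with non-optimal constants, are due to Benson [Be] and Liu [Li].

To my knowledge, the best dimension-free bounds are those of De Ponti and Mondino [DM]. On $\mathrm{RCD}(0,\infty)$ spaces they prove
$$\lambda_1\le\frac4\pi\inf_{T>0}\frac{T}{(1-e^{-T})^2}\;h^2\approx3.13\,h^2.$$
For $K<0$ they prove an implicit bound, from which they derive $\lambda_1\le\max\{\frac{21}{10}\sqrt{|K|}h,\frac{22}5h^2\}$. For $K>0$ their implicit bound is attained, but only by spaces that split off a Gaussian factor [DMS]. These works leave the optimal bound undetermined, even for $K=0$.

### New results

**Theorem 1.** Let $X$ be an $\mathrm{RCD}(0,\infty)$ space. Then $I$ is concave on $(0,1)$, and
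$$\lambda_k\le\frac{\pi^2}4k^2h^2\qquad\text{for all }k\ge1.$$
Equality holds for $k=1$ if and only if there is a function $u$ with $-\Delta u=\lambda_1u$ and $|Du|^2=\lambda_1(1-u^2)$ almost everywhere.

An interval gives equality for every $k$. A circle, or its product with a small flat torus, gives equality for $k=1$. So $\pi^2/4\approx2.47$ is the optimal Buser constant for closed manifolds with $\mathrm{Ric}\ge0$ in every dimension.

For general $K$ we need model spaces. Fix $N\in\{2,3,\dots\}\cup\{\infty\}$. If $N<\infty$, put $\kappa=K/(N-1)$, and let $\mathrm{cs},\mathrm{sn}$ solve $y''+\kappa y=0$ with initial data $(1,0)$ and $(0,1)$. For $H\in\mathbb R$ define
$$J_H(r)=\Big(\mathrm{cs}(r)+\frac H{N-1}\mathrm{sn}(r)\Big)^{N-1}\quad(N<\infty),\qquad J_H(r)=e^{Hr-Kr^2/2}\quad(N=\infty).$$
In the first case we set $J_H=0$ outside the maximal interval around $0$ on which the bracket is positive. Then $J_H(-r)=J_{-H}(r)$, and $J_H(r)$ is nondecreasing in $H$ for $r>0$.

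Call $h>0$ *admissible* if $h\int_0^\infty J_0\ge1$. This is automatic for $K\le0$. Let $b\in(0,\infty]$ be the least number with $h\int_0^bJ_0=1$. The *model* $\mathbb I(K,N,h)$ is $[-b,b]\cap\mathbb R$ with the probability measure $\frac h2J_0(r)\,dr$.

**Theorem 2.** Let $K\in\mathbb R$ and $1<p<\infty$. Suppose that either

1. $X$ is an $\mathrm{RCD}(K,\infty)$ space and $N=\infty$, or
2. $X$ is a closed connected Riemannian manifold of dimension $N\ge 2$ with $\mathrm{Ric}\ge K$.

If $h=h(X)>0$, then $h$ is admissible and
$$\lambda_{1,p}(X)\le\lambda_{1,p}\big(\mathbb I(K,N,h)\big).$$
This is optimal for every admissible $h$. In case 1 the model itself gives equality. In case 2 there are metrics on $S^N$ with $\mathrm{Ric}\ge K$ whose Cheeger constants tend to $h$ and whose $\lambda_{1,p}$ tend to the right-hand side.

For $K=0$ the bound reads $\lambda_{1,p}\le(p-1)\big(\frac{\pi h}{p\sin(\pi/p)}\big)^p$. For $K<0$ there is a simple explicit consequence.

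**Corollary 3.** On an $\mathrm{RCD}(K,\infty)$ space with $K\le0$,
$$\lambda_1\le\frac{2\sqrt2}\pi\sqrt{|K|}\,h+\frac{\pi^2}4h^2.$$

This is smaller than $\max\{\frac{21}{10}\sqrt{|K|}h,\frac{22}5h^2\}$ for every $h>0$. We do not claim that the coefficient $2\sqrt2/\pi$ is optimal.

### Method

The starting point is Parini's reverse Cheeger inequality [Pa], which bounds the first *Dirichlet* eigenvalue of a planar convex set by $\pi^2/4$ times the square of its Dirichlet Cheeger constant. His idea is to pass to the Cheeger set and apply Pólya's estimate [Po] there. Pólya's test function depends only on the volume enclosed by the inner parallel sets, and it works because their perimeters decrease.

Two obstacles arise in Buser's setting.

First, the Cheeger boundary has two sides, and on one of them the parallel perimeters may increase. Buser, Agol and Benson also use parallel sets, but they estimate each side by the worst case. We use a single Pólya-type test function across both sides. The mean curvature enters the two sides with opposite signs, and the gain on one side outweighs the loss on the other (Lemma 7).

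Second, the regularity theory behind the classical estimate for parallel sets is not available in $\mathrm{RCD}(K,\infty)$ spaces. We prove the following substitute.

**Theorem 4.** Let $X$ be an $\mathrm{RCD}(K,\infty)$ space, and let $v\in(0,1)$ with $I(v)<\infty$. There are $H\in\mathbb R$ and a $1$-Lipschitz function $w$ with $m(w\le0)=v$ whose law has a locally bounded density $\rho$ satisfying, for almost every $r\in\mathbb R$,
$$\rho(r)\le I(v)\,e^{Hr-Kr^2/2},\tag{1}$$
$$\rho(r)\le I(v)+\int_0^r(H-Ks)\rho(s)\,ds.\tag{2}$$

In the smooth setting, estimates of this kind are due to Heintze–Karcher [HK] and Gromov [Gr], and concavity of $I$ is known [BP, Mi]. For non-collapsed finite-dimensional RCD spaces, see [APPS], which builds on the heat-flow approach of [MS].

Our proof replaces the perimeter by the heat-content energy, familiar from [Le] and from threshold dynamics [EO]. Its minimizers are essentially superlevel sets of their own heat evolution, so no regularity theory is needed.

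## 2. Preliminaries

Let $w$ be $1$-Lipschitz. The cutoff
$$f_{r,\delta}=\min\{1,(1-(w-r)/\delta)_+\}$$
has slope at most $\delta^{-1}1_{\{r\le w\le r+\delta\}}$. Letting $\delta\downarrow0$ gives
$$\operatorname{Per}(\{w\le r\})\le\frac d{dr}m(w\le r)\tag{3}$$
wherever the derivative exists.

Now let $X$ be $\mathrm{RCD}(K,\infty)$, with heat semigroup $P_t$. Let $\Phi$ be the standard normal distribution function, and let $\mathcal U=\Phi'\circ\Phi^{-1}$, with $\mathcal U(0)=\mathcal U(1)=0$. Put
$$\sigma_t^2=\frac{e^{2Kt}-1}K,\qquad\tau_t^2=\frac{1-e^{-2Kt}}K,$$
both equal to $2t$ when $K=0$. We use four published facts. The inequalities (F1) and (F2) go back to Bakry and Ledoux [BL] in the smooth case.

**(F0)** [AGS]. $X$ is a length space. A Sobolev function with $|Df|\le L$ has an $L$-Lipschitz representative. We have $P_tf(x)=\int f\,dp_{t,x}$ for probability measures $p_{t,x}\ll m$, and the measure $m(dx)p_{t,x}(dy)$ is symmetric. For bounded $f$, the function $P_tf$ is continuous.

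**(F1)** [DM, Proposition 3.1]. If $0\le f\le1$, then $|DP_tf|\le\mathcal U(P_tf)/\sigma_t$.

Apply this to $\tilde f=\delta+(1-2\delta)f$. By (F0), $\Phi^{-1}(P_t\tilde f)$ is $1/\sigma_t$-Lipschitz. Letting $\delta\downarrow0$ gives, for all $x,y\in X$ and $z\in\mathbb R$,
$$P_tf(y)\ge\Phi(z)\ \Longrightarrow\ P_tf(x)\ge\Phi\big(z-d(x,y)/\sigma_t\big).\tag{4}$$

**(F2)** [AM, Theorem 3.1 with $\alpha=0$]. For Lipschitz $f:X\to[0,1]$,
$$\mathcal U(P_tf)\le P_t\sqrt{\mathcal U(f)^2+\tau_t^2|Df|^2}.$$
Both sides are continuous, so this holds at every point.

**(F3)** [DM, proof of Theorem 1.1]. For every Borel set $A$,
$$\int_{X\setminus A}P_t1_A\,dm\le\Big(\frac1{\sqrt{2\pi}}\int_0^t\frac{ds}{\sigma_s}\Big)\operatorname{Per}(A).$$
The factor in brackets is $(1+o(1))\,\sigma_t/\sqrt{2\pi}$ as $t\downarrow0$.

The next lemma is a form of the isoperimetric Harnack inequality of [BGL].

**Lemma 5.** Let $w$ be $1$-Lipschitz, and suppose $p_{t,y}(w\le0)\ge\Phi(z)$. Then for all $r\ge0$ and $x\in X$,
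$$p_{t,x}(w\le r)\ge\Phi\big(z+r/\tau_t-d(x,y)/\sigma_t\big).$$

*Proof.* Let $G(s)=p_{t,y}(w\le s)$. By (F2),
$$\mathcal U(P_tf_{s,\delta}(y))\le(1+\tau_t/\delta)\,p_{t,y}(s\le w\le s+\delta).$$
Hence $\mathcal U(G)\le\tau_tG'$ wherever $G$ is differentiable. If $G(r)<1$, then $\Phi^{-1}\circ G$ is finite and nondecreasing on $[0,r]$, with derivative at least $1/\tau_t$ almost everywhere. So $G(r)\ge\Phi(z+r/\tau_t)$, and this also holds if $G(r)=1$. Now apply (4). ∎

## 3. Proof of Theorem 4

In Steps 1 and 2 we fix $t>0$ and mostly omit it from the notation. Put
$$a=\frac{\sigma}{\sqrt{2\pi}},\qquad\varepsilon=\frac1\tau-\frac1\sigma=\frac{e^{Kt}-1}\sigma.$$
Note that $\varepsilon/\sigma\to K/2$ as $t\downarrow0$.

### Step 1. A nonlocal isoperimetric problem

Define
$$\mathcal E(f)=\int(1-f)P_tf\,dm=\int f\,dm-\|P_{t/2}f\|_2^2.$$
Then $\mathcal E(1-f)=\mathcal E(f)$, and
$$\mathcal E(f+g)-\mathcal E(f)=\int g(1-2P_tf)\,dm-\int gP_tg\,dm.\tag{5}$$

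The set $\mathcal C=\{f:0\le f\le1,\ \int f\,dm=v\}$ is weakly compact in $L^2$. If $f_i\rightharpoonup f$ in $\mathcal C$, then $P_{t/2}f_i\to P_{t/2}f$ pointwise and boundedly, because $p_{t/2,x}\ll m$. So $\mathcal E$ has a minimizer $f$ on $\mathcal C$.

Let $u=P_tf$. By (4), applied to $f$ and $1-f$, we have $0<u<1$ everywhere. Choose $z\in\mathbb R$ with
$$m(u>\Phi(z))\le v\le m(u\ge\Phi(z)).$$
By the first variation in (5), $f$ maximizes $g\mapsto\int gu\,dm$ on $\mathcal C$. Hence, after a change on a null set, $f=1$ on $\{u>\Phi(z)\}$ and $f=0$ on $\{u<\Phi(z)\}$.

The closed set $\Sigma=\{u=\Phi(z)\}$ is nonempty, since $X$ is connected. Define
$$w=d(\cdot,\Sigma)\ \text{ on }\{u\le\Phi(z)\},\qquad w=-d(\cdot,\Sigma)\ \text{ on }\{u\ge\Phi(z)\}.$$
Every path between these two sets meets $\Sigma$, and $X$ is a length space, so $w$ is $1$-Lipschitz. Moreover,
$$1_{\{w<0\}}\le f\le1_{\{w\le0\}}.\tag{6}$$

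For $y\in\Sigma$ we have $p_{t,y}(w\le0)\ge u(y)=\Phi(z)$. Applying Lemma 5 and optimizing over $y\in\Sigma$ gives
$$p_{t,x}(w\le r)\ge\Phi\big(z+r/\tau-|w(x)|/\sigma\big)\qquad(r\ge0,\ x\in X).\tag{7}$$

The construction is invariant under $(f,w,z,v)\mapsto(1-f,-w,-z,1-v)$, and $I(1-v)=I(v)$. We call this *the symmetry*.

### Step 2. The energy of the parallel sets

For $r>0$ and $s\in\mathbb R$ put
$$E=\frac{\mathcal E(f)}a,\qquad Q(r)=\frac{\mathcal E(1_{\{w\le r\}})}a,\qquad\psi(s)=\frac{1-2\Phi(z+\varepsilon s)}a.$$
We claim that for $0<r<r'$,
$$Q(r)\ge\frac1a\int_{\{w>r\}}\Phi\Big(z+\varepsilon r-\frac{w-r}\sigma\Big)dm,\tag{8}$$
$$Q(r)\le E+\int(1_{\{w\le r\}}-f)\,\psi(w)\,dm,\tag{9}$$
$$Q(r')\le Q(r)+\int_{\{r<w\le r'\}}\psi(w)\,dm.\tag{10}$$

Inequality (8) is (7) integrated over $\{w>r\}$.

For (9) take $f_0=f$ and $g=1_{\{w\le r\}}-f$. For (10) take $f_0=1_{\{w\le r\}}$ and $g=1_{\{r<w\le r'\}}$. In both cases $g\ge0$, and $g=0$ on $\{w<0\}$. Since the kernel is symmetric,
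$$\int gP_tg\,dm\ge2\iint_{\{w(y)<w(x)\}}g(x)g(y)\,p_{t,x}(dy)\,m(dx).$$
So (5) gives
$$\mathcal E(f_0+g)-\mathcal E(f_0)\le\int g(x)\big(1-2\Theta(x)\big)\,m(dx),\qquad\Theta(x)=P_t\big(f_0+g1_{\{w<w(x)\}}\big)(x).$$

Suppose $g(x)>0$. If $w(x)>0$, then $f_0+g1_{\{w<w(x)\}}=1_{\{w<w(x)\}}$. Letting the level in (7) increase to $w(x)$, we get
$$\Theta(x)\ge\Phi(z+\varepsilon w(x)).$$
If $w(x)=0$, then $f_0=f$ and $\Theta(x)=u(x)=\Phi(z)$, so the same bound holds. This proves (9) and (10).

### Step 3. Compactness as $t\downarrow0$

By minimality and (F3),
$$\limsup_{t\downarrow0}E_t\le I(v).\tag{11}$$

Let $\delta=\frac12\min\{v,1-v\}$, and fix a ball $B_R(x_0)$ of measure greater than $1-\delta$. By (6), it meets both $\{w_t\le0\}$ and $\{w_t\ge0\}$. Hence $|w_t(x_0)|\le R$, and $|w_t|\le2R$ on the ball.

The nonnegative function $1_{\{w_t\le2R\}}-f_t$ therefore has integral at least $\delta$. It vanishes outside $\{0\le w_t\le2R\}$. Since $Q_t(2R)\ge0$, (9) gives $\max_{[0,2R]}\psi_t\ge-E_t/\delta$, and so
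$$2\Phi(z_t-2R|\varepsilon_t|)-1\le a_tE_t/\delta=O(\sigma_t).$$
Thus $z_t/\sigma_t$ is bounded above for small $t$. By the symmetry it is also bounded below.

Next, (4) gives $\min\{u_t,1-u_t\}\ge\Phi(-|z_t|-|w_t|/\sigma_t)$. Therefore
$$\int\Phi\big(-|z_t|-|w_t|/\sigma_t\big)dm\le\int\big[(1-f_t)u_t+f_t(1-u_t)\big]dm=2a_tE_t\to0.$$
So $|w_t|/\sigma_t\to\infty$ in measure.

Using separability and a diagonal argument, we can now choose a sequence $t\downarrow0$ along which:

- $w_t$ converges pointwise to a $1$-Lipschitz function, denoted $w$ from now on;
- $|w_t|/\sigma_t\to\infty$ almost everywhere;
- $-2z_t/\sigma_t\to H\in\mathbb R$, and hence $\psi_t(s)\to H-Ks$ locally uniformly.

### Step 4. Passing to the limit

Let $\zeta\in C_c(\mathbb R)$, $\zeta\ge0$. Multiply (8) by $\zeta(r)$, integrate over $r>0$, and substitute $r=w_t-\sigma_ts$. This gives
$$\int_0^\infty\zeta Q_t\,dr\ge\int_{\{w_t>0\}}\sqrt{2\pi}\int_0^{w_t/\sigma_t}\zeta(w_t-\sigma_ts)\,\Phi\big(z_t+\varepsilon_t(w_t-\sigma_ts)-s\big)\,ds\,dm.$$
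Here $z_t+\varepsilon_tr\to0$ uniformly for $r\in\operatorname{supp}\zeta$, so the inner integrand is eventually at most $\|\zeta\|_\infty\Phi(1-s)$. Also $\sqrt{2\pi}\int_0^\infty\Phi(-s)\,ds=1$, and $|w_t|/\sigma_t\to\infty$ almost everywhere. Dominated convergence yields
$$\int_0^\infty\zeta Q_t\,dr\ge\int_{\{w_t>0\}}\zeta(w_t)\,dm-o(1).\tag{12}$$

By (9), the $Q_t$ are uniformly bounded on each interval $(0,L]$. Add (12) to its counterpart under the symmetry, and use $m(w_t=0)\to0$. We obtain
$$\int\zeta(w)\,dm\le C_L\int\zeta\,dr\qquad\text{whenever }\operatorname{supp}\zeta\subset[-L,L].$$
So the law of $w$ has a locally bounded density $\rho$.

In particular, all level sets of $w$ are null. By (6), $f_t\to1_{\{w\le0\}}$ almost everywhere, so $m(w\le0)=v$. Now (9) and (11) give, for every $r>0$,
$$\limsup Q_t(r)\le I(v)+\int_0^r(H-Ks)\rho(s)\,ds.$$
Together with (12) and the reverse Fatou lemma, this proves (2) for almost every $r>0$.

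Now let $\zeta\ge0$ be supported in $(0,\infty)$. By (F3) and (3),
$$\int\zeta Q_t\,dr\le(1+o(1))\int\zeta(w_t)\,dm.$$
With (12), this shows that $Q_t\to\rho$ in the sense of distributions on $(0,\infty)$. Passing to the limit in (10), we get, for each $\delta>0$ and almost every $r>0$,
$$\rho(r+\delta)-\rho(r)\le\int_r^{r+\delta}(H-Ks)\rho(s)\,ds.$$
Thus $\rho'\le(H-Kr)\rho$ in distributions on $(0,\infty)$. So $\rho(r)e^{-Hr+Kr^2/2}$ agrees there almost everywhere with a nonincreasing function. By (2), its limit at $0+$ is at most $I(v)$. This proves (1) for $r>0$.

The symmetry replaces $(w,H)$ by $(-w,-H)$, and gives (1) and (2) for $r<0$. ∎

## 4. Proof of Theorem 1

**Concavity.** Suppose $I(v)<\infty$, and apply Theorem 4 with $K=0$. By (1), $I(v)>0$. Put
$$F(r)=m(w\le r),\qquad\ell(s)=I(v)+H(s-v).$$
Then (2) says that $0\le F'\le\ell(F)$ almost everywhere. In particular $\ell\ge0$ on $[0,1]$. The volume coordinate $T=F\circ w$ is Lipschitz, is uniformly distributed on $[0,1]$, and satisfies
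$$\operatorname{lip}T\le\ell(T).\tag{13}$$
Using cutoffs of $T$ as in (3), we get
$$I(s)\le\operatorname{Per}(\{T\le s\})\le\ell(s)\qquad(0<s<1).$$

By (3) applied to the distance from a point, $I(v)<\infty$ for some $v\in(0,1)$. So $I$ is finite everywhere, and the argument applies at every $v$. Thus $I$ has an affine majorant touching it at each point, and $I$ is concave. It follows that $I(s)/s$ is nonincreasing, so $h=2I(1/2)>0$.

**The eigenvalue bound.** Take $v=1/2$. Since $\ell\ge0$ on $[0,1]$, we have $|H|\le h$. Fix $\eta>h$ and set
$$\ell_\eta(s)=\frac\eta2+H\Big(s-\frac12\Big)>0,\qquad Y=\int_0^T\frac{ds}{\ell_\eta(s)}.$$
By (13), $\operatorname{lip}Y\le1$. The law of $Y$ has density proportional to $e^{Hy}$ on $[0,L]$, where
$$L=\frac2\eta\cdot\frac{\operatorname{artanh}x}x,\qquad x=\frac H\eta\in(-1,1).$$
(The quotient is $1$ at $x=0$.)

The Neumann eigenvalues of $-\phi''-H\phi'$ on $[0,L]$ are $0$ and $H^2/4+j^2\pi^2/L^2$ for $j\ge1$. Composing the first $k+1$ eigenfunctions with $Y$ gives
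$$\lambda_k\le\frac{H^2}4+\frac{k^2\pi^2}{L^2}.$$
Since $\operatorname{artanh}x/x\ge1+x^2/3$, we have
$$\Big(\frac x{\operatorname{artanh}x}\Big)^2\le\frac1{1+2x^2/3}\le1-\frac25x^2.$$
Substituting this and letting $\eta\downarrow h$ gives
$$\lambda_k\le\frac{\pi^2}4k^2h^2-\Big(\frac{k^2\pi^2}{10}-\frac14\Big)H^2.\tag{14}$$
The bracket is positive, which proves the bound.

**Equality.** Suppose $\lambda_1=\pi^2h^2/4$. Then $H=0$ by (14), so $\operatorname{lip}T\le h/2$. The function $u=\cos(\pi T)$ satisfies
$$\int u\,dm=0,\qquad\int u^2dm=\tfrac12,\qquad|Du|^2\le\lambda_1(1-u^2).$$
Hence $\lambda_1/2\le\int|Du|^2dm\le\lambda_1/2$. So the gradient bound is an equality almost everywhere. Also $u$ minimizes the Rayleigh quotient among functions of mean zero, so $-\Delta u=\lambda_1u$.

Conversely, let $u$ be as in the statement. By Cheeger's inequality $\lambda_1>0$, so $|u|\le1$ and $\int u\,dm=0$. Testing the equation with $u^n$ gives
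$$(n+1)\int u^{n+1}dm=n\int u^{n-1}dm\qquad(n\ge1).$$
These moments identify the law of $u$ as $ds/(\pi\sqrt{1-s^2})$ on $(-1,1)$. By (F0), $u/\sqrt{\lambda_1}$ is $1$-Lipschitz, so (3) gives $\operatorname{Per}(\{u\le0\})\le\sqrt{\lambda_1}/\pi$. Thus $h\le2\sqrt{\lambda_1}/\pi$, and equality holds. ∎

## 5. Proof of the inequality in Theorem 2

Let $q=p/(p-1)$ and $\lambda=\lambda_{1,p}(X)$. Fix $v\in(0,1/2]$ with $I(v)<\infty$. In both cases of the theorem there are $H\in\mathbb R$ and a $1$-Lipschitz function $w$ with $m(w\le0)=v$ whose law has a density
$$\rho\le I(v)J_H.\tag{15}$$

In case 1 this is Theorem 4. In case 2 it is the classical Heintze–Karcher estimate for an isoperimetric region of volume $v$ [HK, Gr, Mo]. There $w$ is the signed distance to the boundary of the region, negative inside, and $H$ is the constant mean curvature of the regular part of the boundary. Shortest geodesics to the boundary end at regular points, and along them the Jacobian of the normal exponential map is at most $J_H$.

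Put
$$\eta=\frac{I(v)}v,\qquad\tilde\rho=\frac\rho v,\qquad\rho_H=\eta J_H,\qquad S(r)=\int_0^r\tilde\rho,\qquad S_H(r)=\int_0^r\rho_H.$$
Then $\eta>0$, $S(-\infty)=-1$, $S(+\infty)\ge1$, and $|S|\le|S_H|$. Hence
$$\int_0^\infty\rho_{H'}\,dr\ge1\qquad\text{whenever }|H'|\le|H|.\tag{16}$$

Let $\mathcal G$ be the class of nonzero, even, Lipschitz functions $g\ge0$ that are nonincreasing on $[0,\infty)$ and compactly supported in $(-1,1)$. For $g\in\mathcal G$ define
$$B_H(g)=\int g(S_H)^q\rho_H^{1-q}\,dr.$$
The integral is taken over the support of $g\circ S_H$. By (16), this is a compact interval on which $\rho_H>0$.

**Lemma 6 (a two-sided Pólya test function).** For every $g\in\mathcal G$,
$$\lambda^{q-1}B_H(g)\le\int_{-1}^1|g'|^q\,ds.$$

*Proof.* Let $\phi'=(g(S_H)/\rho_H)^{q-1}$ on the support of $g\circ S_H$, and $\phi'=0$ elsewhere. Then $\phi$ is bounded, Lipschitz and $C^1$. Write $B=B_H(g)$. Since $\tilde\rho\le\rho_H$,
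$$\int|\phi'|^p\tilde\rho\,dr\le B.$$
Since $g(S_H)\le g(S)$, and $g\circ S$ has compact support, we have for every $c\in\mathbb R$
$$B=\int\phi'g(S_H)\,dr\le\int\phi'g(S)\,dr=-\int(\phi-c)g'(S)\tilde\rho\,dr\le\|\phi-c\|_{L^p(\tilde\rho)}\|g'\|_{L^q}.$$
Testing $\lambda$ with $\phi\circ w$ gives $\lambda\le B^{1-p}\|g'\|_{L^q}^p$, which is the claim. ∎

**Lemma 7 (zero mean curvature is the worst case).** For every $g\in\mathcal G$, $B_H(g)\ge B_0(g)$.

*Proof.* In this proof $H$ varies over the range allowed by (16). For $s\in[0,1)$ define $\beta_H(s)\ge0$ by $S_H(\beta_H(s))=s$, and put
$$j_H(s)=\rho_H(\beta_H(s)),\qquad R_H(s)=\int_0^{\beta_H(s)}\rho_H^{1-q}\,dr.$$
By Fubini's theorem,
$$B_H(g)=\int_0^1\big(R_H(s)+R_{-H}(s)\big)\,(-g^q)'(s)\,ds.$$
So it suffices to show that $R_H(s)+R_{-H}(s)$ is nondecreasing in $H\ge0$.

*Claim: $j_H\ge j_{-H}$ for $H>0$.* Both functions solve
$$jj''=-K-\frac{(j')^2}{N-1},\qquad j(0)=\eta,$$
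with $j'(0)=\pm H$. The last term of the equation is absent when $N=\infty$. The equation conserves
$$\big((j')^2+(N-1)K\big)j^{2/(N-1)}\quad(N<\infty),\qquad(j')^2+2K\log j\quad(N=\infty),$$
and this quantity has the same value for the two solutions.

For small $s>0$ we have $j_H>j_{-H}$. Suppose the two first meet at $s_1>0$. There the squares of their derivatives agree, while the derivatives themselves differ by ODE uniqueness. Hence $j_H'(s_1)<0<j_{-H}'(s_1)$. So $j_H'$ has changed sign from positive to negative, and $j_{-H}'$ from negative to positive.

If $K\ne0$ this is impossible, because $j''$ has the sign of $-K$ at every zero of $j'$. If $K=0$, the conserved quantity shows that $j'$ has no zero. The claim follows.

Now let $\xi_H=\partial_H\log\rho_H$. Explicitly,
$$\xi_H=\frac{\mathrm{sn}}{\mathrm{cs}+H\,\mathrm{sn}/(N-1)}\quad(N<\infty),\qquad\xi_H(r)=r\quad(N=\infty).$$
Where $r\ge0$ and $\rho_H(r)>0$, this function is nonnegative, increasing in $r$, and nonincreasing in $H$. Differentiating $S_H(\beta_H(s))=s$ gives
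$$\partial_H\beta_H(s)=-\frac1{j_H(s)}\int_0^s\xi_H(\beta_H(s'))\,ds'.$$
Therefore $\partial_HR_H(s)=-D(H)$, where
$$D(H)=(q-1)\int_0^{\beta_H(s)}\xi_H\,\rho_H^{1-q}\,dr+j_H(s)^{-q}\int_0^s\xi_H(\beta_H(s'))\,ds'.$$
For $H>0$ and nonnegative arguments we have
$$\rho_H\ge\rho_{-H},\qquad\beta_H\le\beta_{-H},\qquad\xi_H\le\xi_{-H},\qquad j_H\ge j_{-H}.$$
So $D(H)\le D(-H)$, term by term. Thus $\partial_H(R_H+R_{-H})=D(-H)-D(H)\ge0$. ∎

The two lemmas give
$$\lambda^{q-1}\int g(S_0)^q\rho_0^{1-q}\,dr\le\int_{-1}^1|g'|^q\,ds\qquad(g\in\mathcal G).\tag{17}$$
This inequality depends on $v$ only through $\eta$. Choose a sequence of volumes with $\eta\to h$. By (16), $h$ is admissible. By Fatou's lemma, (17) holds with $\rho_0=hJ_0$.

It remains to dualize, and we may assume $\lambda>0$. Let $\chi\ge0$ be bounded, not almost everywhere zero, and compactly supported in $[0,b)$. Define $g\in\mathcal G$ by
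$$g(S_0(r))=\int_r^b\chi\rho_0\qquad(0\le r<b),$$
so that $g'(S_0)=-\chi$. For bounded Lipschitz $\phi$, Fubini's theorem, Hölder's inequality and (17) give
$$\int_0^b|\phi-\phi(0)|\,\chi\rho_0\,dr\le\int_0^b|\phi'|\,g(S_0)\,dr\le\lambda^{-1/p}\Big(\int_0^b|\phi'|^p\rho_0\Big)^{1/p}\Big(\int_0^b\chi^q\rho_0\Big)^{1/q}.$$
Taking the supremum over $\chi$ yields
$$\lambda\int_0^b|\phi-\phi(0)|^p\rho_0\,dr\le\int_0^b|\phi'|^p\rho_0\,dr.$$
The same holds on $(-b,0)$. Adding the two inequalities gives $\lambda\le\lambda_{1,p}(\mathbb I(K,N,h))$. ∎

## 6. Optimality in Theorem 2

**The model has Cheeger constant $h$.** The set $\{r\le0\}$ has measure $1/2$ and perimeter at most $h/2$, so the Cheeger constant is at most $h$.

For the converse, take $\eta=h$ in the definition of $j_0$. Then $j_0(s)\ge h(1-s)$ on $[0,1)$. Indeed, $j_0\ge h$ if $K\le0$, and $j_0$ is positive and concave with $j_0(0)=h$ if $K>0$. So the model density at $r$ is at least $h$ times the mass of $(|r|,b)$. By Fubini's theorem,
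$$h\int|\phi-\phi(0)|\,dm\le\int|\phi'|\,dm$$
for bounded Lipschitz $\phi$. Hence $\operatorname{Per}(A)\ge h\min_c\int|1_A-c|\,dm=h\,m(A)$ whenever $m(A)\le1/2$.

**Case 1.** For $N=\infty$ the model is an interval with weight proportional to $e^{-Kr^2/2}$, so it is $\mathrm{RCD}(K,\infty)$. It therefore gives equality.

**Case 2.** Let $N<\infty$, and suppose first that $J_0(b)>0$. For small $\epsilon>0$, the function
$$\min\{\epsilon\,\mathrm{cs}(r),\ \mathrm{sn}(b-r),\ \mathrm{sn}(b+r)\}$$
satisfies $y''+\kappa y\le0$ in distributions. Convolve it with a sufficiently narrow, even, nonnegative mollifier, normalized to fix all solutions of $y''+\kappa y=0$. The result $y=y_\epsilon$ has these properties:

- it is smooth and positive on $(-b,b)$, and $y''+\kappa y\le0$;
- it equals $\mathrm{sn}(b-|r|)$ near $\pm b$;
- $y_\epsilon/\epsilon\to\mathrm{cs}$ boundedly and pointwise on $(-b,b)$.

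So $dr^2+y^2g_{S^{N-1}}$ is a smooth metric on $S^N$. Its radial sectional curvatures are $-y''/y\ge\kappa$, and its tangential ones are $(1-y'^2)/y^2$.

To bound the latter, put $W=y'^2+\kappa y^2$. Since $W'=2y'(y''+\kappa y)$, the function $W$ does not decrease in the direction in which $y$ decreases. Moving in that direction, we reach either a pole, where $W=1$, or a critical point of $y$, where $W=O(\epsilon^2)$. Hence $W\le1$ for small $\epsilon$, so the tangential curvatures are at least $\kappa$. Thus $\mathrm{Ric}\ge K$.

As $\epsilon\to0$, these manifolds converge to $\mathbb I(K,N,h)$ in the measured Gromov–Hausdorff sense. The remaining case $J_0(b)=0$ occurs only for $K>0$ and the least admissible $h$. That model is a limit of the others, so by a diagonal argument it too is a limit of such manifolds.

By Ambrosio and Honda [AH], both the Cheeger constant and $\lambda_{1,p}$ are continuous under measured Gromov–Hausdorff convergence of $\mathrm{RCD}(K,\infty)$ probability spaces of uniformly bounded diameter. This completes the proof of Theorem 2. ∎

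## 7. Proof of Corollary 3

The case $K=0$ is contained in Theorem 1, so let $K<0$. Use (17) with $p=2$, $N=\infty$, and any finite $\eta=I(v)/v$ with $v\le1/2$. In the variable $s=S_0(r)$ it reads
$$\lambda_1\int_{-1}^1\frac{g(s)^2}{j_0(|s|)^2}\,ds\le\int_{-1}^1g'(s)^2\,ds.$$
Since $j_0\ge\eta$, we have $j_0''=|K|/j_0\le|K|/\eta$. Hence
$$j_0(s)\le\eta(1+\alpha^2s^2),\qquad\alpha=\frac{\sqrt{|K|/2}}\eta.$$

Put $\theta=\arctan\alpha$, $\omega=\pi/(2\theta)>1$, and
$$g(s)=\sqrt{1+\alpha^2s^2}\,\cos\big(\omega\arctan(\alpha s)\big)\qquad(|s|\le1).$$
Then $g$ is even and nonnegative, $g(\pm1)=0$, and
$$-g''=\frac{\alpha^2(\omega^2-1)}{(1+\alpha^2s^2)^2}\,g.$$
In particular $g$ is concave, so $(g-\delta)_+$, extended by zero, lies in $\mathcal G$ for small $\delta>0$. Letting $\delta\downarrow0$ and integrating by parts gives
$$\lambda_1\le\frac{|K|}2(\omega^2-1).\tag{18}$$

Let $y=\cot\theta=\eta\sqrt{2/|K|}$. We claim that
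$$\omega^2\le1+\frac4\pi y+\frac{\pi^2}4y^2.\tag{19}$$

Suppose $y\ge\pi/6$. The expansion $\sin^{-2}\theta=\sum_{n\in\mathbb Z}(\theta-n\pi)^{-2}$, with the terms $\pm n$ paired, gives $\sin^{-2}\theta\ge\theta^{-2}+\frac13$. That is, $\theta^{-2}\le y^2+\frac23$. So $\omega^2\le\frac{\pi^2}4y^2+\frac{\pi^2}6$, and (19) follows from $\frac{\pi^2}6<\frac53\le1+\frac4\pi y$.

Suppose $y\le\pi/6$, and put $x=2y/\pi\le1/3$. Since $\theta\ge\frac\pi2-y$,
$$\omega^2\le\frac1{(1-x)^2}=1+2x+\frac{3-2x}{(1-x)^2}x^2\le1+2x+\frac{21}4x^2=1+\frac4\pi y+\frac{21}{\pi^2}y^2.$$
As $21/\pi^2<\pi^2/4$, this proves (19).

Combining (18) and (19) gives
$$\lambda_1\le\frac{2\sqrt2}\pi\sqrt{|K|}\,\eta+\frac{\pi^2}4\eta^2.$$
Letting $\eta\to h$ finishes the proof. ∎
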